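# Collapse and strong cosmic censorship in $T^2$-symmetric spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract**

Strong cosmic censorship is proved for $T^2$-symmetric solutions of the vacuum Einstein equations with spatial topology $T^3$ and cosmological constant $\Lambda\ge0$. For an open and dense set of smooth initial data, the maximal globally hyperbolic development has no extension whose metric is Hölder continuous with any positive exponent. When $\Lambda=0$ this holds for every non-flat solution with non-zero twist. The proof shows that the twist makes two spatial directions collapse at the boundary of an extension, whereas only one can do so. No description of the singularity, which is expected to be oscillatory, is needed.

## 1. Introduction

The strong cosmic censorship conjecture asserts that the maximal globally hyperbolic development of generic initial data for the Einstein equations cannot be enlarged. An *extension* of a smooth four-dimensional spacetime $(M,g)$ is a smooth isometric embedding onto a proper subset of a connected four-dimensional manifold with a continuous Lorentzian metric. It will be called a *Hölder extension* if this metric is of class $C^{0,\alpha}_{\rm loc}$ for some $\alpha>0$. This includes metrics of class $C^2$, Lipschitz metrics, and metrics in $W^{1,p}_{\rm loc}$ with $p>4$. An extension need not satisfy any field equations or have any symmetry.

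Strong restrictions are known when the boundary of $M$ in a smooth extension is a compact Cauchy horizon. Rendall [15] showed that such a horizon carries Riemannian metrics which collapse along its generators with bounded curvature and diameter. Killing vectors tangent to the generators were constructed, under suitable hypotheses, in [13, 14]. A proof of the conjecture, even within a symmetry class, must also exclude extensions across an arbitrarily small and irregular piece of boundary. Here this is done for spacetimes with an action of the two-torus, by a local study of the directions which collapse.

Initial data on $T^3=S^1\times T^2$ are called *$T^2$-symmetric* if they are invariant under translations of the second factor. They are called *polarized* if, in some fixed basis of the Lie algebra of $T^2$, the restrictions of both fundamental forms to the orbits are diagonal. The spacetime metrics to be considered have the form
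$$g=-N^2dt^2+L^2d\theta^2+G_{ab}\,\xi^a\xi^b,\qquad \xi^a=dx^a+A^ad\theta,\qquad \det G=t^2. \tag{1}$$
Here $a,b\in\{1,2\}$, the coordinates $\theta,x^1,x^2$ have period one, and the coefficients are smooth functions of $(t,\theta)$. Thus $t$ is the area of the orbits. The Killing vectors are $X_a=\partial/\partial x^a$. The vectors $e_0=N^{-1}\partial_t$ and $e_1=L^{-1}(\partial_\theta-A^aX_a)$ form an orthonormal frame normal to the orbits. The *twist* is defined by
$$c_a=t\,dX_a^\flat(e_0,e_1)=\frac{t}{NL}\,G_{ab}\,\partial_tA^b. \tag{2}$$
In vacuum the $c_a$ are constants, determined by the initial data. The Gowdy spacetimes are the special solutions for which both vanish.

The main result is the following.

**Theorem 1** *Let $(M,g)$ be the maximal globally hyperbolic development of smooth $T^2$-symmetric data on $T^3$ for the equations ${\rm Ric}=\Lambda g$, $\Lambda\ge0$, with non-zero twist. If $\Lambda=0$ suppose that $g$ is not flat, and if $\Lambda>0$ suppose that the data are not polarized. Then $(M,g)$ has no Hölder extension.*

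These hypotheses hold on an open and dense set of data (Theorem 3), so strong cosmic censorship follows in this class. Theorem 1 will be deduced from a statement which allows matter.

**Theorem 2** *Let $g$ be a metric of the form (1) on $M=(0,\infty)\times T^3$ whose Einstein tensor satisfies the dominant energy condition. Suppose that ${\rm Ric}(X,Z)=0$ whenever $X$ is tangent and $Z$ is normal to an orbit, and that the twist is not identically zero. Then $(M,g)$ has no Hölder extension.*

In vacuum with $\Lambda=0$, generic $C^2$-inextendibility was proved for polarized Gowdy spacetimes by Chruściel, Isenberg and Moncrief [7], and for Gowdy spacetimes on $T^3$ by Ringström [16]. Both proofs rest on asymptotic expansions at the singularity. With non-zero twist, asymptotics are available for special families, such as polarized solutions close to certain Kasner solutions [1]. The general solution is expected to oscillate indefinitely [3].

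The closest earlier work is that of Dafermos and Rendall, from whom the idea of extending the Killing vectors to the boundary is taken. They excluded $C^2$ extensions in the expanding direction [9]. They also proved the $C^2$ form of the conjecture in $T^2$ symmetry when collisionless matter is present [10], and Smulevici [19, 20] treated $\Lambda>0$. The matter is essential to that argument. In vacuum, [10] shows that certain open parts of a Cauchy horizon would be Killing horizons, but does not exclude them. The vacuum problem is still listed as open in [12].

The proof of Theorem 2 occupies sections 2 and 3. In section 2 the Killing vectors are shown to be continuous up to the boundary of any Hölder extension. In section 3 the twist is shown to make $t^{-2}$ integrable near the boundary. It follows that at some boundary point the Killing vectors span a null plane. Near that point one direction in the orbits collapses, while certain curves of constant $\theta$ stay a definite distance apart. The twist also forces the $\theta$ direction to collapse, and this gives a contradiction. Section 4 contains the proof of Theorem 1, the genericity statement and some examples.

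## 2. Continuity of the Killing vectors

Throughout sections 2 and 3, suppose that $(M,g)$ satisfies the hypotheses of Theorem 2 and has a Hölder extension with exponent $\alpha\le1$. Identify $M$ with its image, and denote the extended metric by $g$ as well. The level sets of $t$ are compact Cauchy surfaces of $M$.

The following result of Sbierski is used ([17], Lemma 2.17 and [18], Proposition 2.2). If a globally hyperbolic spacetime $M$ has an extension, then there are coordinates $y=(y^0,\bar y)$ on a box in the extension, in which the metric is as close to the Minkowski metric as desired, and a Lipschitz function $f$ with $f(0)=0$, with two properties. The graph $H=\{y^0=f(\bar y)\}$ lies in the boundary of $M$, and the part of the box on one side of $H$ lies in $M$. Thus $\partial/\partial y^0$ can be taken to be timelike. After changing the sign of $y^0$ if necessary, the side in question is $y^0>f(\bar y)$.

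Let $K\ge1$ be a Lipschitz constant for $f$. For small $R>0$ put
$$D=\{|\bar y|<R,\ f(\bar y)<y^0<10KR\},\qquad y_*=(8KR,0).$$
A segment from a point of $\bar D$ to a point of the open ball $B(y_*,R)$ lies in $D$, except possibly for its initial point. Hence the sets
$$D_\mu=y_*+\mu(\bar D-y_*),\qquad \tfrac12\le\mu<1,$$
are compact, exhaust $D$, and are star-shaped with respect to every point of $B(y_*,R/2)$.

In this section norms are Euclidean and $[\,\cdot\,]_\alpha$ is the Hölder seminorm. Let $\eta$ be the constant matrix $g(0)$. The first lemma is a form of Korn's inequality.

**Lemma 1** *Let $E\subset\mathbb R^4$ be compact and star-shaped with respect to every point of $B(y_*,r_0)$. Let $w$ be a smooth map from a neighbourhood of $E$ to $\mathbb R^4$, with Jacobian matrix $W$, and let $S=\eta W+W^T\eta$. Then $[W]_\alpha\le C[S]_\alpha$ on $E$. Moreover, any $y,y'\in E$ are joined in $E$ by a path of length at most $C|y-y'|$. The constant depends only on $\alpha$, $\eta$ and an upper bound for ${\rm diam}(E)/r_0$.*

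**Proof** With indices lowered by $\eta$,
$$2\partial_i\partial_jw_k=\partial_iS_{jk}+\partial_jS_{ik}-\partial_kS_{ij}.$$
Let $\psi$ be a smooth function of integral one supported in the unit ball. When $\bar B(y,r)\subset E$ put
$$U(y,r)=\int W(y+rv)\psi(v)\,dv.$$
Differentiate in $y$ or $r$, insert the identity above, replace $S$ by $S-S(y)$, and integrate by parts in $v$. This gives $|dU|\le Cr^{\alpha-1}[S]_\alpha$.

Given $y,y'\in E$, let $\lambda=\min(1,2|y-y'|/r_0)$ and consider the polygon with vertices
$$(y,0),\quad \big((1-\lambda)y+\lambda y_*,\tfrac12\lambda r_0\big),\quad \big((1-\lambda)y'+\lambda y_*,\tfrac12\lambda r_0\big),\quad (y',0).$$
It lies in the domain of $U$, since $E$ is star-shaped and the middle side has length at most $\lambda r_0/2$. Its total length is at most $C\lambda r_0\le 2C|y-y'|$. Integrating $dU$ along it gives $|W(y)-W(y')|\le C(\lambda r_0)^\alpha[S]_\alpha$, which is the first assertion. Projecting the polygon to $E$ gives the second. ∎

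The next proof contains a boundary version of the regularity of isometries of Hölder metrics (cf. [5]). Its last step is an averaging device familiar from the theory of transformation groups [4].

**Lemma 2** *If $R$ is small enough, every constant linear combination $X$ of $X_1$ and $X_2$ extends continuously to $\bar D$. If the extension vanishes at $q\in\bar D$, then $|X(y)|\le C|y-q|$ on $D$.*

**Proof** Let $\phi_s$, $s\in\mathbb R^2$, be the isometry of $M$ which translates $(x^1,x^2)$ by $s$. Fix $\mu$, and let $\beta\le\frac12$ be a positive number to be chosen. Suppose that $\phi_s(D_\mu)$ lies in the coordinate box and that $w=\phi_s-{\rm id}$ satisfies
$$|w|\le R,\qquad |W|\le\beta\qquad\text{on }D_\mu. \tag{3}$$
Let $\hat g$ be the matrix $g\circ\phi_s$. The isometry condition $(I+W)^T\hat g(I+W)=g$ can be written
$$S=g-\hat g-(\hat g-\eta)W-W^T(\hat g-\eta)-W^T\hat gW.$$
By (3) and Lemma 1, $\phi_s$ has a bounded Lipschitz constant on $D_\mu$. Hence $[\hat g]_\alpha\le C$, and also $|\hat g-\eta|\le CR^\alpha$. Lemma 1 now gives
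$$[W]_\alpha\le C_1+C_1(R^\alpha+\beta)[W]_\alpha,$$
with $C_1$ independent of $s$, $\mu$, $\beta$ and small $R$. The left side is finite, because $\phi_s$ is smooth near $D_\mu$.

Choose $\beta$ so that $C_1\beta\le\frac14$ and $13K\beta\le\frac12$. Since ${\rm diam}\,D\le13KR$, this implies $\beta\,{\rm diam}\,D\le R/2$. Then choose $R$ so that $C_1R^\alpha\le\frac14$, so that $2C_1({\rm diam}\,D)^\alpha\le\beta/4$, and so that the closed $R$-neighbourhood of $\bar D$ lies in the box. Finally choose $s_0>0$ so that $|w(y_*)|\le R/4$ and $|W(y_*)|\le\beta/4$ for $|s|\le s_0$.

For these $s$, condition (3) implies $[W]_\alpha\le2C_1$. It therefore implies the stronger inequalities $|W|\le\beta/2$ and $|w|\le R/2$. The set of $s$ in the disc $|s|\le s_0$ for which (3) holds is thus open and closed, and it contains zero. So (3) holds on the whole disc. Letting $\mu\to1$ shows that on $D$ the maps $w$ are uniformly Lipschitz and their derivatives are uniformly Hölder continuous.

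Let $X=v^aX_a$ with $|v|=1$. Since $X$ is invariant under its own flow,
$$\phi_{s_0v}(y)-y=B(y)X(y),\qquad B(y)=\int_0^{s_0}d\phi_{\sigma v}(y)\,d\sigma.$$
The matrix $B$ is Hölder continuous on $D$ and satisfies $|s_0^{-1}B-I|\le\frac12$. The left side is Lipschitz on $D$. Both assertions follow. ∎

In particular, $G_{ab}=g(X_a,X_b)$ and $t=(\det G)^{1/2}$ are continuous on $\bar D$. A $y^0$-line approaching $H$ is a timelike curve with no endpoint in $M$, so along it $t$ tends to zero or to infinity. The second possibility is now excluded. Therefore $t=0$ on $H\cap\bar D$, and $\partial t/\partial y^0>0$ on $D$.

## 3. Collapse of a second direction

Write $|c|^2=G^{ab}c_ac_b$, and let $T$ denote the Einstein tensor. The curvature hypotheses enter only through the next lemma. In vacuum its content is a standard part of the field equations in these coordinates [2, 11].

**Lemma 3** *The $c_a$ are constant. For every non-zero constant linear combination $X$ of the $X_a$,*
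$$\partial_t\Big(\frac LN\Big)\ge\frac{NL|c|^2}{2t},\qquad \partial_t\big(L\,g(X,X)^{1/2}\big)\ge0. \tag{4}$$

**Proof** The divergence of the two-form $dX_a^\flat$ is a constant multiple of ${\rm Ric}(X_a,\cdot)$. Its components normal to the orbits are non-zero multiples of $\partial_tc_a$ and $\partial_\theta c_a$. These derivatives therefore vanish.

The components of the antisymmetric tensor $\nabla X_a$ are
$$g(\nabla_{X_b}X_a,X_d)=0,\qquad g(\nabla_{e_i}X_a,X_b)=\tfrac12e_i(G_{ab}),\qquad g(\nabla_{e_0}X_a,e_1)=\frac{c_a}{2t}.$$
The identity $\Box G_{ab}=2g(\nabla X_a,\nabla X_b)-2{\rm Ric}(X_a,X_b)$ thus becomes
$$\Box G_{ab}=G^{de}g(\nabla G_{ad},\nabla G_{be})-t^{-2}c_ac_b-2{\rm Ric}(X_a,X_b).$$
Since $\log t=\frac12\log\det G$, it follows that
$$-\frac1{tNL}\,\partial_t\Big(\frac LN\Big)=\Box\log t=-\frac{|c|^2}{2t^2}-G^{ab}{\rm Ric}(X_a,X_b).$$
The trace $G^{ab}{\rm Ric}(X_a,X_b)$ equals $T(e_0,e_0)-T(e_1,e_1)$, which is non-negative. This proves the first inequality.

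Let $\lambda_1\le\lambda_2$ be the eigenvalues of $\frac12G^{-1}\partial_tG$, so that $\lambda_1+\lambda_2=1/t$. The second fundamental form $\Theta=\frac12e_1(G)$ of an orbit within a level set of $t$ is trace-free. Hence that level set has scalar curvature $-|\Theta|^2$, and the Hamiltonian constraint reads
$$\frac2{N^2}\Big(\frac{\partial_t\log L}{t}+\lambda_1\lambda_2\Big)=|\Theta|^2+\frac{|c|^2}{2t^2}+2T(e_0,e_0)\ge0.$$
Consequently $\partial_t\log\big(L\,g(X,X)^{1/2}\big)\ge-t\lambda_1\lambda_2+\lambda_1=t\lambda_1^2\ge0$. ∎

The volume form of $g$ is $tNL\,dt\wedge d\theta\wedge dx^1\wedge dx^2$. Since $L/N>0$, integrating the first inequality in (4) shows that $|c|^2t^{-2}$ is integrable over $\{t\le t_1\}$ for every $t_1$. On $D$ the functions $t$ and $G_{ab}$ are bounded, and the $c_a$ are constants which are not both zero. Hence
$$\inf_D|c|>0,\qquad \int_D|c|^2t^{-2}\,d^4y<\infty. \tag{5}$$

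A constant rotation of the basis $X_a$ and of the coordinates $x^a$ preserves the form (1). The periods of the $x^a$ play no further role. In any such basis put
$$A=A^1,\qquad \ell=L\,G_{22}^{1/2}.$$
By (2) and the Cauchy–Schwarz inequality, $t|\partial_tA|\le NL(G^{11})^{1/2}|c|$. Using $G^{11}=G_{22}/t^2$ and (5) gives
$$t|\partial_tA|\le C\,\frac{NL|c|^2}{t}\qquad\text{on }D. \tag{6}$$

The problem will now be reduced to one on a surface.

**Lemma 4** *After a rotation of the basis $X_a$, there is a surface $P\subset D$ with coordinates $(t,z)\in(0,\epsilon_0]\times J$, where $J$ is a compact interval, and a smooth function $\chi$ on $P$, with the following properties. Regard $\theta$ as a real function on $P$, and write*
$$\omega=d\chi+A\,d\theta=\omega_t\,dt+\omega_z\,dz,\qquad d\omega=F\,dt\wedge dz.$$
*Then:*

*(i) $\partial\theta/\partial z>0$;*

*(ii) the quadratic form $\ell^2d\theta^2+t^2\omega^2$ on $P$ is positive definite and is at least $dz^2$;*

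*(iii) $\int_P(|\omega_t|+t|F|)\,dt\,dz<\infty$.*

**Proof** Suppose that $X_1$ and $X_2$ were linearly dependent at every point $q$ of $H$ with $|\bar y|<R$. At each such point some non-trivial constant combination vanishes, and Lemma 2 gives $t(y)\le C|y-q|$. The integral of $t^{-2}$ along every $y^0$-line in $D$ would then diverge, contrary to (5). So there is such a point $q$ at which $X_1$ and $X_2$ are independent.

The matrix $G(q)$ is singular. Rotate the basis so that $G_{11}(q)=G_{12}(q)=0$. Then $X_1(q)$ is null, and $X_2(q)$ is spacelike and orthogonal to it. Choose a spacelike vector $Z$ orthogonal to both. The vectors $\partial/\partial y^0$, $Z$, $X_1(q)$, $X_2(q)$ form a basis of $\mathbb R^4$. Let $\rho$ and $z$ be the first two linear coordinates associated with it.

Consider the tensors
$$\gamma=G_{22}\,g-X_2^\flat\otimes X_2^\flat=-G_{22}N^2dt^2+\ell^2d\theta^2+t^2(\xi^1)^2,\qquad \nu=\gamma(X_1,\cdot)=t^2\xi^1.$$
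Both are continuous on $\bar D$ by Lemma 2. At $q$ they satisfy $\nu(Z)=0$, $\nu(\partial/\partial y^0)\ne0$ and $\gamma(Z,Z)>0$. For a constant $\kappa$ let $\omega=\xi^1+\kappa\,d\rho$. Then
$$\hat\gamma=-G_{22}N^2dt^2+\ell^2d\theta^2+t^2\omega^2=\gamma+2\kappa\,\nu\,d\rho+\kappa^2t^2d\rho^2$$
is also continuous on $\bar D$.

Choose $\kappa$ so that $\kappa\,\nu(\partial/\partial y^0)$ is large and positive at $q$. Then $\hat\gamma(q)$ is positive definite on the plane $\Pi$ spanned by $\partial/\partial y^0$ and $Z$. In a neighbourhood of $q$ in $\bar D$, the affine planes parallel to $\Pi$ are transverse to the span of the $X_a$, and $\hat\gamma$ is uniformly positive definite on them. After multiplying $z$ by a constant, $\hat\gamma\ge dz^2$ on these planes.

By (5) and Fubini's theorem, one of these planes, as close to $q$ as desired, has the property that $|c|^2t^{-2}$ is integrable over its intersection with $D$. Along each line of constant $z$ in this plane, $t$ increases from the value zero on $H$ with positive derivative. Hence the plane contains, within the chosen neighbourhood, a region $P$ with coordinates $(t,z)\in(0,\epsilon_0]\times J$.

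As $P$ is simply connected, $\theta$ and $x^1$ lift to real functions on it. Put $\chi=x^1+\kappa\rho$. Transversality to the orbits gives $\partial\theta/\partial z\ne0$, and so (i) holds after changing the sign of $z$ if necessary. Property (ii) follows from $\hat\gamma\le\ell^2d\theta^2+t^2\omega^2$.

For (iii), note first that $t^2\omega=\nu+\kappa t^2d\rho$ is bounded. Thus $|\omega_t|\,dt\le Ct^{-2}d\rho$ along the lines of constant $z$. Next, contracting the volume form with $X_1$ and $X_2$ shows that $tNL\,|dt\wedge d\theta|\le C|d\rho\wedge dz|$ on $P$. Since $d\omega=\partial_tA\,dt\wedge d\theta$, inequality (6) gives
$$t|d\omega|\le C|c|^2t^{-2}|d\rho\wedge dz|.$$
Both bounds are integrable by the choice of the plane and the lower bound for $|c|$. ∎

By (i), the curves of constant $\theta$ in $P$ are graphs $z=\zeta(t)$. They could conceivably leave $P$ through its sides, or run together as $t\to0$. The next lemma controls both possibilities.

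**Lemma 5** *There are $\epsilon,d>0$ and an interval $I=[\theta_-,\theta_+]$ such that a part of $P$ is parametrized by $(t,\theta)\in(0,\epsilon]\times I$, and on this part*
$$z(t,\theta_+)-z(t',\theta_-)\ge d\qquad\text{for all }t,t'\in(0,\epsilon].$$

**Proof** Let $e(z)=\int_0^{\epsilon_0}t|F(t,z)|\,dt$. Call $z_1\in J$ *good* if
$$\int_0^{\epsilon_0}|\omega_t(t,z_1)|\,dt<\infty\qquad\text{and}\qquad\Big|\int_{z_1}^ze\,\Big|\le\tfrac12|z-z_1|\quad\text{for all }z\in J.$$
By (iii) the first condition holds almost everywhere, and $\int_Je$ can be made arbitrarily small by decreasing $\epsilon_0$. By the Hardy–Littlewood maximal inequality, $\epsilon_0$ can therefore be fixed so that the good values have positive measure.

We claim that if $z_1\ne z_2$ are good and $\epsilon$ is small enough, then no curve of constant $\theta$ in $\{t\le\epsilon\}$ joins the lines $z=z_1$ and $z=z_2$. Suppose that $\Gamma$ is such a curve. After shortening it, and exchanging the labels if necessary, it is a graph $z=\zeta(t)$, $t_1\le t\le t_2$, which stays between the two lines and has $\zeta(t_i)=z_i$. Assume $z_1<z_2$; the other case is symmetric.

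For $z\in[z_1,z_2]$ let $\tau(z)$ be the least $t\ge t_1$ with $\zeta(t)=z$. This function is increasing and is at most $\epsilon$. By (ii), $\omega$ does not vanish on the tangent to $\Gamma$, and $|\omega|\ge|dz|/t$ there. Hence
$$\Big|\int_\Gamma\omega\Big|\ge\int_{t_1}^{t_2}\frac{|\zeta'(t)|}{t}\,dt\ge\int_{z_1}^{z_2}\frac{dz}{\tau(z)}.$$

Extend $\zeta$ by the constant $z_2$ to $[t_2,\epsilon_0]$. Apply Stokes' theorem to the region $t_1\le t\le\epsilon_0$, $z_1\le z\le\zeta(t)$. In this region $t\ge\tau(z)$, so
$$\Big|\int_\Gamma\omega\Big|\le C_2+\int_{z_1}^{z_2}\frac{e(z)}{\tau(z)}\,dz,$$
where
$$C_2=\int_0^{\epsilon_0}\big(|\omega_t(t,z_1)|+|\omega_t(t,z_2)|\big)\,dt+\int_J|\omega_z(\epsilon_0,z)|\,dz$$
is finite and independent of $\epsilon$ and $\Gamma$. The superlevel sets of $1/\tau$ are intervals starting at $z_1$. Since $z_1$ is good, it follows that $\int e/\tau\le\frac12\int1/\tau$. Combining these estimates gives $z_2-z_1\le2C_2\epsilon$, which proves the claim.

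Now take six good values $z_1<\dots<z_6$, and choose $\epsilon$ so that the claim holds for each consecutive pair. Let $\theta_-$ and $\theta_+$ be the values of $\theta$ at $(\epsilon,z_2)$ and $(\epsilon,z_5)$. As $t$ decreases, the curves of constant $\theta$ through these points stay in $z_1<z<z_3$ and $z_4<z<z_6$ respectively. In particular they are defined for all $t\in(0,\epsilon]$. By (i), the region between them has the required properties, with $d=z_4-z_3$. ∎

The aim is now to join the two sides of this region by a path which is short for $\ell^2d\theta^2+t^2\omega^2$. A curve of constant $t$ need not be short, since $\chi$ may oscillate rapidly along it. The following variant of the rising sun construction of F. Riesz removes the oscillations.

**Lemma 6** *Let $\chi$ be a smooth function on $(0,\delta]\times I$ with $\partial_t\chi$ nowhere zero. Then there are Lipschitz functions $I\to(0,\delta]$ along whose graphs $\int t\,|d\chi|$ is arbitrarily small.*

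**Proof** It may be assumed that $\partial_t\chi>0$. Put
$$u=\chi(\delta,\cdot),\qquad h=\min_I\big(u-\chi(\delta/2,\cdot)\big)>0.$$
Divide $I$ into $n\ge2$ closed intervals so that the oscillation of $u$ on the union of any two adjacent ones is less than $h$. For $0<\sigma\le\delta/2$ let
$$b(\theta)=\max\big(\chi(\sigma,\theta),\ \min u-h\big).$$
Then $\min u-h\le b\le u-h$.

Let $\theta_i$ be a maximum point of $b$ on the $i$th interval, and put $\theta_0=\theta_-$ and $\theta_{n+1}=\theta_+$. On each interval $[\theta_i,\theta_{i+1}]$ the maximum of $b$ is attained at an endpoint. On this interval define
$$\hat b(\theta)=\max_{[\theta_i,\theta]}b\quad\text{if }b(\theta_i)\le b(\theta_{i+1}),\qquad \hat b(\theta)=\max_{[\theta,\theta_{i+1}]}b\quad\text{otherwise}.$$
The function $\hat b$ agrees with $b$ at each $\theta_i$, is Lipschitz on $I$, and is monotone on each of the $n+1$ pieces. Its total variation is therefore at most
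$$V=(n+1)(\max u-\min u),$$
which does not depend on $\sigma$. By the choice of the partition, $\chi(\sigma,\cdot)\le b\le\hat b<u$.

Where $\hat b>b$ the function $\hat b$ is locally constant. Where $\hat b=b>\chi(\sigma,\cdot)$ it takes the value $\min u-h$. Hence $\hat b'=0$ almost everywhere on the set $\{\hat b>\chi(\sigma,\cdot)\}$.

The equation $\chi(t(\theta),\theta)=\hat b(\theta)$ defines a Lipschitz function $t:I\to[\sigma,\delta]$. It equals $\sigma$ at almost every point where $\hat b'\ne0$. Along its graph $\int t\,|d\chi|\le\sigma V$, and $\sigma$ is arbitrary. ∎

**Proof of Theorem 2** Work on the region $(0,\epsilon]\times I$ of Lemma 5. It lies in $D$, so $G_{22}$ is bounded above there and $|c|$ is bounded below. By (4),
$$\partial_t\Big(\frac LN\Big)^2\ge\frac{L^2|c|^2}{t}\ge\frac{\ell^2}{Ct}.$$
Thus $\int_0^\epsilon\ell^2\,dt/t<\infty$ for each $\theta\in I$. By the second inequality in (4), $\ell$ is non-decreasing in $t$. It follows that $\ell$ is bounded and that $\ell\to0$ as $t\to0$.

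By (4) and (6),
$$t|A(t,\theta)|\le t|A(\epsilon,\theta)|+C\int_t^\epsilon\frac ts\,\partial_s\Big(\frac LN\Big)\,ds.$$
The function $\partial_s(L/N)$ is non-negative, and its integral over $(0,\epsilon]$ is at most $(L/N)(\epsilon,\theta)$. So $t|A|$ is also bounded, and it tends to zero for each $\theta$ by dominated convergence. Therefore the functions
$$m_\delta(\theta)=\sup_{0<t\le\delta}\big(\ell+t|A|\big)$$
tend to zero in $L^1(I)$ as $\delta\to0$. Fix $\delta\le\epsilon$ with $\int_Im_\delta\,d\theta<d/2$.

By Lemma 4(ii), $\partial_t\chi\ne0$ in the coordinates $(t,\theta)$, and for $t\le\delta$
$$|dz|\le\ell\,|d\theta|+t\,|d\chi+A\,d\theta|\le m_\delta\,|d\theta|+t\,|d\chi|.$$
Lemma 6 provides a Lipschitz graph over $I$ in $\{t\le\delta\}$ with $\int t\,|d\chi|<d/2$. The values of $z$ at its endpoints then differ by less than $d$. This contradicts Lemma 5. ∎

## 4. Strong cosmic censorship

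To apply Theorem 2 to the Cauchy problem, the range of the area must be known. Consider the maximal globally hyperbolic development of smooth $T^2$-symmetric vacuum data on $T^3$, with $\Lambda\ge0$ and non-zero twist. The following results are available.

(a) For a suitable time orientation, the development is $(t_0,\infty)\times T^3$ with a metric of the form (1), for some $t_0\ge0$ ([2, 6, 8]; see also [20], Proposition 1).

(b) If $\Lambda=0$, then $t_0=0$ unless the solution is a flat Kasner solution [11].

(c) If $\Lambda>0$, then $t_0=0$ unless the data are polarized ([20], Theorem 2).

**Proof of Theorem 1** By (a)–(c), the development has the form (1) with $t\in(0,\infty)$. Its Einstein tensor $-\Lambda g$ satisfies the dominant energy condition, and its Ricci tensor is proportional to $g$. Thus Theorem 2 applies. ∎

As in the Gowdy case [16], genericity will be expressed in terms of data on a level set of the area. Let $\mathcal D_\Lambda$ be the set of smooth $T^2$-symmetric solutions of the vacuum constraints on $T^3$ for which all orbits have the same area and are expanding. Give it the $C^\infty$ topology.

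**Theorem 3** *For every $\Lambda\ge0$ there is an open and dense subset of $\mathcal D_\Lambda$ whose maximal globally hyperbolic developments have no Hölder extension.*

**Proof** Let $k$ be the second fundamental form of the data. Let $p>0$ and $\Sigma$ be the trace and the trace-free part of its restriction $k_{ab}$ to the orbits. As before, put $\Theta=\frac12e_1(G)$. The constraints say that the quantities $c_a=2t\,k(e_1,X_a)$ are constant and that
$$e_1(p)=-\langle\Sigma,\Theta\rangle,\qquad 2p\,k(e_1,e_1)=|\Sigma|^2+|\Theta|^2-\tfrac12p^2+\frac{|c|^2}{2t^2}+2\Lambda.$$
The last equation determines $k(e_1,e_1)$. Hence the constants $c_a$ may be changed freely, and any trace-free tensor which is pointwise orthogonal to $\Theta$ may be added to $\Sigma$.

Let $\mathcal G$ be the set of data for which the twist is non-zero and the matrices $G_{ab}(\theta)$, $k_{ab}(\theta)$, $\theta\in S^1$, together span the space of symmetric $2\times2$ matrices. This set is open, and its elements are not polarized. It contains no flat Kasner data, since in that spacetime $G$ is everywhere a linear combination of two fixed matrices. By (a)–(c) and Theorem 2, data in $\mathcal G$ have the asserted property.

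It remains to prove density. An arbitrarily small change makes the twist non-zero. If $\Theta$ vanishes identically, then $G$ is constant and $\Sigma$ is unrestricted. In that case a small change makes $\Sigma$ take two linearly independent values, which gives the spanning condition.

Otherwise, let $\Theta^\perp$ be obtained by rotating $\Theta$ through a right angle in the plane of trace-free symmetric tensors. Replace $\Sigma$ by $\Sigma+\varepsilon\Theta^\perp$. At a point where $\Theta\ne0$, the matrices $G_{ab}$, $\partial_\theta G_{ab}$ and $k_{ab}$ are then independent for all small $\varepsilon\ne0$. Since $\partial_\theta G$ lies in the span of the values of $G$, the new data belong to $\mathcal G$. ∎

Theorem 2 also applies to the following matter models, whenever the twist is non-zero and the metric has the form (1) with $t\in(0,\infty)$.

**Example 1** A $T^2$-invariant scalar field with a non-negative potential. Its gradient is normal to the orbits, so the mixed components of $T$ vanish.

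**Example 2** A perfect fluid whose four-velocity is normal to the orbits and whose pressure is bounded in absolute value by its energy density.

Neither the hypothesis on the twist nor that on the range of $t$ can be dropped from Theorem 2. The flat Kasner metric $-d\tau^2+\tau^2du^2+dv^2+dw^2$ on $(0,\infty)\times T^3$ extends analytically across a compact Cauchy horizon. For the action generated by $\partial_u$ and $\partial_w$, the area takes all positive values but the twist vanishes. For the action generated by $\partial_u+\partial_v$ and $\partial_w$, the twist is non-zero but the area is bounded away from zero.

Two questions are not answered here. The first is whether the curvature blows up at the singularity, since the proof gives no information about curvature. The second concerns extensions which are merely continuous, or continuous with square integrable connection. Hölder continuity was used only to prove Lemma 2. A continuous extension of a spacetime as in Theorem 1, if one exists, must therefore be one in which the conclusions of that lemma fail.
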